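\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathbf{d}}
\newcommand{\ang}[1]{\langle #1\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\spt}{spt}

\title[Vortex lines do not cross]{Vortex lines do not cross in the parabolic $U(1)$-Higgs equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

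\begin{abstract}
As $\eps\to0$, the gradient flow of the self-dual $U(1)$-Higgs energies converges to an integral Brakke flow of codimension two. In dimension three, two strands of this flow can collide, and Brakke's formulation does not determine what happens next. We prove that they never pass through each other. At a transversal collision in a flat region, for every angle and all initial data of bounded energy, the limit is not the classical curve shortening flow, even though the latter stays smooth. In particular, if the collision is an isolated singularity of the limit, then the two lines reconnect.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Disjoint hypersurfaces moving by mean curvature stay disjoint. This fails in higher codimension: for an open set of initial data, two curves moving by curvature in a three-manifold collide in finite time. The classical flow does not notice the event, and the curves pass through each other. Brakke's weak formulation \cite{Brakke} also allows them to exchange ends or to stay attached at a junction. Collisions are thus the simplest source of non-uniqueness that is specific to higher codimension, and one would like to know which continuation a natural regularization selects.

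We study this question for the gradient flow of the self-dual $U(1)$-Higgs energies
$$E_\eps(u,\nabla)=\int_M\Big(|\nabla u|^2+\eps^2|F_\nabla|^2+\frac{(1-|u|^2)^2}{4\eps^2}\Big).$$
Here $u$ is a section of a Hermitian line bundle over a closed oriented Riemannian manifold $M$, and $\nabla=\nabla_0-i\alpha$ is a metric connection with curvature $F_\nabla=-i\omega$. The flow is
\begin{equation}\label{gf}
\partial_tu=-\nabla^*\nabla u+\tfrac1{2\eps^2}(1-|u|^2)u,\qquad \partial_t\alpha=-d^*\omega+\eps^{-2}\ang{iu,\nabla u}.
\end{equation}
Building on the stationary theory of \cite{PS}, Parise, Pigati and Stern \cite{PPS} proved that the energy measures of solutions with bounded energy subconverge to $2\pi$ times an integral Brakke flow of codimension two. For suitable initial data, this flow is an enhanced motion in the sense of Ilmanen \cite{Ilmanen}.

In dimension three the limit describes the motion of vortex lines, and the physics literature expects colliding vortex lines to reconnect. Rigorous results construct particular solutions that do so. This was done by Enciso and Peralta-Salas \cite{EP} for the Gross--Pitaevskii equation, and by Geevechi and Jerrard \cite{GJ} for nearly parallel filaments in abelian Higgs models. As pointed out in \cite{GJ}, the convergence theory for \eqref{gf} is compatible both with reconnection and with its absence. Our main theorem rules out crossing for all solutions.

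Let $\gamma^1_t,\gamma^2_t$ be smooth arcs moving by curvature, which pass through a point $x_0$ at time $t_0$ with unit tangents $a_1,a_2$ and curvature vectors $\kappa_1,\kappa_2$. We say that they \emph{collide transversally} at $(x_0,t_0)$ if
$$\det(a_1,a_2,\kappa_1-\kappa_2)\ne0.$$
This says that the two spacetime tracks meet transversally, so the condition is stable under perturbation.

\begin{theorem}\label{main}
Let $\dim M=3$, and let $(u^\eps_t,\nabla^\eps_t)$ be smooth solutions of \eqref{gf} with $|u^\eps_0|\le1$ and $E_\eps(u_0^\eps,\nabla_0^\eps)\le\Lambda$, whose energy measures converge to $(\mu_t)$ along a sequence $\eps\to0$. Let $\gamma^1,\gamma^2$ collide transversally at $(x_0,t_0)$, where $t_0>0$ and $M$ is flat near $x_0$. Then there is no neighborhood of $(x_0,t_0)$ in which
$$\mu_t=2\pi\big(\mathcal H^1\llcorner\gamma^1_t+\mathcal H^1\llcorner\gamma^2_t\big).$$
\end{theorem}

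There is no restriction on the angle, no symmetry assumption, and no preparation of the initial data. In the next statement the arcs are oriented by the degree of $u^\eps$.

\begin{corollary}\label{reconnect}
Let the solutions and $(x_0,t_0)$ be as above. Suppose that, near $x_0$ and for $t<t_0$, the limit consists of two arcs of multiplicity one which are smooth up to time $t_0$ and collide transversally at $(x_0,t_0)$. Suppose also that the limit is a smooth embedded flow of multiplicity one in a punctured spacetime neighborhood of $(x_0,t_0)$. Then the lines reconnect: for $t>t_0$, in a small ball about $x_0$, the incoming end of each arc is joined to the outgoing end of the other.
\end{corollary}

\begin{remark}
In the torus $\R^3/10\mathbb Z^3$, take the horizontal circle of radius $\sqrt{1-2t}$ about the origin together with the static vertical geodesic through $(\frac12,0,0)$. This flow is smooth for $t<\frac12$, and it is an enhanced motion without cancellation. It has a transversal collision at $t=\frac38$. Hence neither it nor any nearby classical flow is a limit of solutions of \eqref{gf}. So the limits of \eqref{gf} obey a selection principle that is invisible at the level of Brakke flows and enhanced motions. In particular, the weak--strong uniqueness anticipated in \cite{PPS} cannot extend past the first transversal collision.
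\end{remark}

\begin{remark}
We do not prove that reconnection always occurs. We have not excluded that the lines remain attached at a quadruple point for some time. Such a point should be modeled on an entire critical point with four ends, and these are unstable by a theorem of Badran \cite{Badran}; see also \cite{BGH}. We also do not treat curved metrics near $x_0$, or dimensions $n\ge4$.
\end{remark}

The difficulty is that the collision takes place at scale $\eps$, where no description of the solution is available, and that it may cost only $O(\eps)$ energy. We never analyze the collision itself. Instead we start from the crossed configuration and go backward in time, using three facts.

First, the solution looks like the same cross $\R a_1\cup\R a_2$ at all scales between the distance of the lines and the macroscopic scale. This follows from a \L ojasiewicz inequality for the Gaussian density at positive $\eps$, in the tradition of \cite{Simon,CM}; compare \cite{TW} for triple junctions of Brakke flows.

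Second, two separated lines saturate the upper bound $2$ for the Gaussian density, to first order at large scales. So almost no energy was dissipated in their past, and they were already separated a little earlier. Iterating, either the lines had always been crossed, or we obtain an entire critical point with two separated and undeflected vortex lines.

Third, no such critical point exists, because non-parallel lines attract. This attraction is known from formal point-source computations \cite{BR,Speight}, and we prove the version that we need.

\subsection{Outline of the paper}
Section \ref{s:pre} collects identities and the results of \cite{PPS} that we use. Section \ref{s:line} describes a single vortex line, with a polynomial rate. The three facts above are proved in Sections \ref{s:cone}, \ref{s:split} and \ref{s:attr}. In Section \ref{s:proof} we deduce Theorem \ref{main} and Corollary \ref{reconnect}.

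\section{Preliminaries and notation}\label{s:pre}

We work in the flat region and identify two-forms with vector fields. Let $b$ and $\psi$ be the vector fields corresponding to $\eps\omega$ and to $(Y,Y')\mapsto2\ang{i\nabla_Yu,\nabla_{Y'}u}$. Set
$$h=\frac{1-|u|^2}{2\eps},\quad j=\ang{iu,\nabla u},\quad e=|\nabla u|^2+|b|^2+h^2,\quad D=h^2-|b|^2,\quad J=\psi+2hb,$$
and $\mu_t=e\,dx$. The velocity $v$, the translation fields $\iota_Y$ and the stress-energy tensor $T$ are
$$v=(\dot u,\eps\dot\alpha),\qquad \iota_Y=(\nabla_Yu,\eps\,\omega(Y,\cdot)),\qquad T(Y,Y')=e\,Y\cdot Y'-2\ang{\iota_Y,\iota_{Y'}}.$$
By \cite[Sections 2--3]{PPS},
\begin{gather}
\tr T=e+2D,\qquad \dv T\cdot Y=-2\ang{v,\iota_Y},\label{divT}\\
\frac d{dt}\int\zeta e=-2\int\zeta|v|^2-2\int\ang{v,\iota_{\nabla\zeta}},\label{energy}
\end{gather}
and, when $\eps=1$,
\begin{equation}\label{bochner}
(\partial_t-\Delta+|u|^2)h=|\nabla u|^2,\qquad(\partial_t-\Delta+|u|^2)b=\psi.
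\end{equation}
For a unit vector $a$ we have Bogomolny's decomposition
\begin{equation}\label{bog}
e-J\cdot a=(|\nabla u|^2-\psi\cdot a)+|b-ha|^2\ge|\iota_a|^2.
\end{equation}
In particular $|J|\le e$. The left-hand side of \eqref{bog} is a nonnegative quadratic form in $(\nabla u,b,h)$, and $J=ea$, $T=e\,a\otimes a$ on its kernel. Therefore
\begin{equation}\label{bog2}
|J-ea|+|T-e\,a\otimes a|\le C\sqrt{e\,(e-J\cdot a)}.
\end{equation}
As a two-form, $J=\omega+dj$. So $\dv J=0$, and for a compact oriented surface $\Sigma$ with $|u|\ge\frac12$ on $\partial\Sigma$,
\begin{equation}\label{flux}
\int_\Sigma J\cdot n=2\pi\deg(u,\partial\Sigma)+O\Big(\eps\int_{\partial\Sigma}e\Big).
\end{equation}

\subsection{Blow-ups and a priori estimates}
The \emph{blow-up at $(p,t,r)$} of a solution is its parabolic dilation by $1/r$ about $(p,t)$. It solves \eqref{gf} with parameter $\eps/r$. We write $\mu^{p,r}_{t}(A)=r^{-1}\mu_t(p+rA)$. The letter $\eps$ always denotes the parameter of the flow under discussion.

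For a fixed small $\beta_0>0$, let $Z=\{|u|^2<1-\beta_0\}$ be the vortex set in spacetime, and let
$$\varrho(x,t)=\sup\{s:Z\cap(B_s(x)\times[t-s^2,t])=\emptyset\}.$$
By \emph{flow} we mean, from now on, a blow-up of one of the given solutions near $(x_0,t_0)$ at a sufficiently small scale. By \cite[Propositions 3.4, 3.5, 4.1, Corollary 3.6 and Lemma 4.2]{PPS}, every flow satisfies $|u|\le1$ and
\begin{gather}
\mu_t(B_R(x))\le CR,\label{growth}\\
|b|\le h+1,\qquad e\le Ch^2+1,\label{modica}\\
e\le C\eps^{-2}\exp(-c\varrho/\eps)+\eps^2,\label{decay}\\
\mu_{t-c_0s^2}(B_s(x))\ge cs\quad\text{if }(x,t)\in Z\text{ and }s>\eps,\label{clear}
\end{gather}
with uniform constants. A further blow-up at scale $r$ improves \eqref{modica} to $|b|\le h+r$ and $e\le Ch^2+r^2$. In the blow-up at scale $\eps$, the last term of \eqref{decay} becomes $\eps^4$. At that scale all covariant derivatives of $u$, $b$ and $v$ are uniformly bounded, by \eqref{modica} and parabolic regularity. Such blow-ups therefore subconverge smoothly, modulo gauge.

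From \eqref{energy} and \eqref{growth} we also get
\begin{equation}\label{diss}
\int_{t-R^2}^{t+R^2}\int_{B_R(x)}|v|^2\le CR.
\end{equation}
A time $t$ is \emph{$K$-good in $\Omega$} if $\frac1{2s}\int_{t-s}^{t+s}\int_\Omega|v|^2\le K$ for all $0<s\le1$. Then also $\int_\Omega|v|^2\le K$ at time $t$. Good times are supplied by \eqref{diss} and the weak-$(1,1)$ bound for the maximal function.

\subsection{Static limits}
For a union of lines $S$ we write $[S]=2\pi\mathcal H^1\llcorner S$. Two measures are \emph{$\delta$-close in $\Omega$} if their integrals differ by at most $\delta\|\zeta\|_{C^1}$ for all $\zeta\in C^1_c(\Omega)$. With $\rho=(4\pi)^{-1/2}\exp(-|x|^2/4)$, we set
$$\dd(\mu,\nu)=\sup\Big\{\Big|\int\rho\zeta\,d(\mu-\nu)\Big|:\|\zeta\|_{C^1}\le1\Big\}.$$
This metrizes weak convergence among measures satisfying \eqref{growth}.

\begin{proposition}[\cite{PPS}]\label{compact}
Consider blow-ups of flows at scales tending to zero, with parameters $\eps\to0$. Suppose that $\iint|v|^2\to0$ on compact subsets of an open set $\Omega\times I$. Along a subsequence, $\mu_t\to2\pi|V|$ locally uniformly in $t\in I$, where $V$ is a stationary integral $1$-varifold in $\Omega$. Compact subsets of $(\Omega\setminus\spt V)\times I$ are eventually disjoint from $Z$. If $\int|v|^2\to0$ locally at some time, then at that time $T\,dx\to2\pi\,a\otimes a\,d|V|$, where $a$ is the unit tangent.
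\end{proposition}

This is the form in which rectifiability and integrality are proved in \cite[Sections 5--6]{PPS}. The limit is independent of time by \eqref{energy}. It is a stationary generalized varifold with a positive lower density bound, hence rectifiable by \cite{AS}. Section 6 of \cite{PPS} shows that if such a sequence converges to a multiple of a line, then the multiple lies in $2\pi\mathbb N$; one applies this to a diagonal sequence converging to a tangent line. The claim on $Z$ follows from \eqref{clear}.

For the last claim, recall that $V$ is locally a finite network of segments \cite{AA}. Any limit $\bar T$ of $T\,dx$ is symmetric, divergence-free and bounded by $C|V|$. On a segment through $0$ with a normal vector $n$, testing with $\zeta(x)(x\cdot n)w$ for constant $w$ gives $\bar Tn=0$. The bounds $T(a,a)\le e$ and $\tr T\ge e-o(1)$ in $L^1_{loc}$ then identify $\bar T$.

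\section{The structure of a single vortex line}\label{s:line}

We first show that, at a good time, a flow which is close to a line at one scale is concentrated in a tube of width $O(\eps)$. The idea of controlling directions by a conserved flux goes back to \cite{AA}.

\begin{lemma}\label{thin}
For every small $\eta>0$ there are $\delta,c,C>0$ with the following property. Let $t$ be $K$-good in $B_{4\ell}(q)$, where $\eps/\delta\le\ell\le\delta$ and $K\ell\le\delta$. Let $\mu_t^{q,\ell}$ be $\delta$-close to $[\R a]$ in $B_4$, with $|a|=1$. Then for $|y|\le\ell$ there is a point $z(y)\in B_{\eta\ell}(q+ya)$, with $(z(y)-q)\cdot a=y$, such that:
\begin{enumerate}[(i)]
\item $\varrho(x,t)\ge c|x-z(y)|-C\eps$ for all $x\in B_{2\ell}(q)$ with $|(x-z(y))\cdot a|\le\frac12|x-z(y)|$;
\item if $\Sigma_y\perp a$ is the disk of radius $\ell/2$ about $q+ya$, then $P(y):=\int_{\Sigma_y}Ta$ satisfies $|P(y)-2\pi a|\le\eta$;
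\item $|z(y)-z(y')|\le C|y-y'|+C\eps$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Allard's theorem there is $\delta_1>0$ such that, if $V$ is stationary and integral in $B_4$ and $2\pi|V|$ is $\delta_1$-close to a line through $0$, then $V$ is a single line of multiplicity one in $B_{7/2}$. Fix $\eta'\ll\eta$. In a blow-up at scale $\ell'\le\ell$, the dissipation rate is at most $K\ell'\le\delta$. So by Proposition \ref{compact}, for $\delta$ small, the following holds whenever $B_{4\ell'}(q')\subset B_{4\ell}(q)$ and $\ell'\ge\eps/(4\delta)$.
\begin{itemize}
\item[$(*)$] If $\mu_t^{q',\ell'}$ is $\delta_1$-close in $B_4$ to a line through $0$, then there is a line $\Gamma$ such that, in the blow-up at $(q',t,\ell')$, both $\mu_0$ and $T$ are $\eta'$-close in $B_3$ to those of $\Gamma$, and $Z\cap(B_3\times[-1,0])$ lies within $\eta'$ of $\Gamma$.
\end{itemize}
Applying $(*)$ at $(q,\ell)$ and using \eqref{decay}, we see that $T$ is negligible on $\partial\Sigma_{y'}$ for $|y'|\le\frac32\ell$. By \eqref{divT}, $P$ oscillates by at most $C\sqrt\delta$ in this range. Hence $|P-2\pi a|\le C(\eta'+\sqrt\delta)$, which gives (ii).

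Fix $y$, let $\Pi$ be the plane of $\Sigma_y$, and put $\ell_m=2^{-m}\ell$ and $q_1=q+ya$. Let $\Gamma_1$ be given by $(*)$ at $(q_1,\ell_1)$. Suppose that we have found $\Gamma_1,\dots,\Gamma_m$, with directions within $\eta$ of $a$, and let $q_{m+1}=\Gamma_m\cap\Pi$. Then $(*)$ applies at $(q_{m+1},\ell_{m+1})$. It gives a line $\Gamma_{m+1}$ which is $C\eta'$-close to $\Gamma_m$ at this scale; call its direction $a'$.

We have $|q_{i+1}-q_i|\le C\eta'\ell_i$ for $i\le m$. So the location of $Z$ at the scales $\ell,\ell_1,\dots,\ell_{m+1}$ gives $\varrho(x,t)\ge c|x-q_{m+1}|$ for the points $x$ in (i), with $q_{m+1}$ in place of $z(y)$, provided $|x-q_{m+1}|\ge\ell_{m+1}$. By \eqref{decay}, a smooth average of $P$ over $|y'-y|<\ell_{m+1}/4$ is therefore within $C(\eta'+\sqrt\delta)$ of $2\pi a'$. Thus $|a'-a|\le C(\eta'+\sqrt\delta)\le\eta$, and the induction continues. We stop when $\ell_m<\eps/\delta$ and set $z(y)=q_m$. This proves (i).

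By (i), (ii) and \eqref{decay}, there is a point $x\in\Sigma_{y'}$ with
\begin{equation}\label{core}
|x-z(y')|\le C\eps,\qquad e(x)\ge c\eps^{-2}.
\end{equation}
Then $\varrho(x,t)\le C\eps$, and (i) for $y$ gives (iii).
\end{proof}

Next we show that the line is straight and satisfies the vortex equations, up to a polynomial error. For related estimates on critical points, see \cite{DHP}.

\begin{lemma}\label{rate}
In the situation of Lemma \ref{thin}, with $\eta$ fixed and small, let $L$ be large enough and suppose that $20L\eps\le\ell$ and $\eps+K\eps\le L^{-10}$. For $|y|\le\ell/2$ there is a unit vector $a'$, within $C\eta$ of $a$ or $-a$, such that in $B_{L\eps}(z(y))$
\begin{align*}
\eps^2e&\le C\exp(-c\,r'/\eps)+CL^{-10},\\
\eps^2\big(|J-ea'|+|T-e\,a'\otimes a'|\big)&\le CL^{-c}\exp(-c\,r'/\eps)+CL^{-10},
\end{align*}
where $r'$ is the distance from the line $z(y)+\R a'$. Moreover, $u$ has degree one around this oriented line.
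\end{lemma}

\begin{proof}
Blow up at $(z(y),t,\eps)$, and measure $y'$ in the new units, starting from $y$. Now $\int|v|^2\le L^{-10}$ and $|b|\le h+L^{-10}$. By interpolation with the uniform derivative bounds, $|v|+|\nabla v|\le CL^{-2}$ in $B_{9L}$.

\emph{Straightness.} Let $M(y')=\int_{\Sigma_{y'}}x\times Ta$. Test \eqref{divT} with translations and rotations between two disks. For $|y'|\le8L$ this gives $|P(y')-P(0)|\le CL^{-4}$ and $|M(y')-M(0)|\le C$. By Lemma \ref{thin}(i), $M(y')=z(y')\times P(y')+O(1)$. So $|z(y')\times a'|\le C$ for $a'=P(0)/|P(0)|$. Together with \eqref{decay}, this proves the bound for $e$ in $B_{8L}$.

\emph{A Caccioppoli inequality.} Let $x^\perp$ be the component of $x$ orthogonal to $a'$. Let $\zeta$ be a product of cutoffs in $x\cdot a'$ and $|x^\perp|$, equal to $1$ on $B_{4L}$ and supported in $B_{8L}$. We test \eqref{divT} with $\zeta^2x^\perp$, using
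$$\tr T-T(a',a')=2D+2|\iota_{a'}|^2,\qquad |T(a',x^\perp)|\le2|\iota_{a'}||x^\perp|\sqrt e,\qquad\int_{B_{8L}}|x^\perp|^2e\le CL.$$
Since $D\ge-CL^{-10}\sqrt e$, Young's inequality gives $\int\zeta^2(|\iota_{a'}|^2+|D|)\le C/L$. These quantities are uniformly Lipschitz. Writing $h_\pm=h\mp b\cdot a'$, so that $h_+h_-=D+|b\times a'|^2$, we obtain
\begin{equation}\label{product}
|h_+h_-|+|\iota_{a'}|^2\le CL^{-1/4}\quad\text{in }B_{3L}.
\end{equation}

\emph{The vortex equations.} By \eqref{bochner},
\begin{equation}\label{hpm}
(\partial_t-\Delta+|u|^2)h_\pm=|\nabla u|^2\mp\psi\cdot a'\ge0,
\end{equation}
and $|\partial_th_\pm|\le CL^{-2}$. So the functions $h_\pm+CL^{-2}$ are positive supersolutions of $-\Delta+1$.

Let $x_1\in B_{3L/2}$ be one of the points \eqref{core}. By \eqref{modica}, $h(x_1)\ge c$. Replacing $a'$ by $-a'$ if necessary, we may assume that $h_-\ge c$ on a ball of fixed size about $x_1$. Comparison with $\exp(-r)/r-\exp(-L)/L$, where $r=|x-x_1|$, gives $h_-\ge cL^{-1/10}$ for $r\le\frac1{20}\log L+1$. In this ball, \eqref{product} gives $|h_+|\le CL^{-3/20}$. By interpolation, $|\Delta h_+|\le CL^{-1/10}$ for $r\le\frac1{20}\log L$. Now \eqref{bog}, \eqref{product} and \eqref{hpm} give $e-J\cdot a'\le CL^{-1/10}$ there.

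The balls about neighboring points $x_1$ overlap in points where $e\ge c$, so they all select the same sign of $a'$. Outside these balls, $e\le CL^{-c}$ in $B_L$. Thus $e-J\cdot a'\le CL^{-c}$ in $B_L$, and the second estimate follows from \eqref{bog2} and the first one.

Finally, these estimates show that the flux of $J$ through $\Sigma_0$ in the direction of $a'$ is $|P(0)|+O(L^{-c})$. This is close to $2\pi$, so the degree is one by \eqref{flux}.
\end{proof}

\begin{corollary}\label{parity}
Let $V$ be as in Proposition \ref{compact}, with $\Omega=\R^3$ and density $2$ at infinity. Then $V$ is either a cone about some point or the union of two disjoint lines.
\end{corollary}

\begin{proof}
The density of $V$ at any point of its support is $1$, $\frac32$ or $2$. At a point of density $2$, the monotonicity formula shows that $V$ is a cone. At a point of density $\frac32$, three segments of multiplicity one meet. By Lemma \ref{rate}, applied at good times, each of them carries flux $\pm2\pi+o(1)$, which contradicts $\dv J=0$. If the density is $1$ everywhere, then $V$ is a union of disjoint lines.
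\end{proof}

\section{Uniqueness of the cone at intermediate scales}\label{s:cone}

Fix non-parallel unit vectors $a_1,a_2$ in the plane $\{x_3=0\}$, and let $X=\R a_1\cup\R a_2$. Constants may now depend on $X$. In this section and the next, $U_k$ is a sequence of flows, obtained by blowing up at scales tending to zero, such that
\begin{equation}\label{standing}
\eps_k\to0,\qquad\mu^k_t\to[X]\quad\text{locally uniformly in }t\in\R.
\end{equation}

\subsection{Monotonicity}
For $t=-\tau<0$, let $\rho_\tau=(4\pi\tau)^{-1/2}\exp(-|x|^2/4\tau)$ and $\phi=v-\iota_{x/2\tau}$. Testing \eqref{divT} with $\rho_\tau Y$ gives
\begin{equation}\label{weighted}
\int\rho_\tau\Big(T:DY-\frac{x\cdot Y}{2\tau}\,e\Big)=2\int\rho_\tau\ang{\phi,\iota_Y}.
\end{equation}
Let $\zeta$ be a function of $x/\sqrt\tau$. Combining \eqref{energy} with \eqref{weighted} for $Y=\zeta x/2\tau$, we get the following version of the monotonicity formula of \cite{PPS}:
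\begin{equation}\label{huisken}
\frac d{dt}\int\rho_\tau\zeta e=-\int\rho_\tau\Big(2\zeta|\phi|^2+\frac{\zeta D}\tau+2\ang{\phi,\iota_{\nabla\zeta}}\Big).
\end{equation}

Given a center $(p,t)$ for $U_k$ and $r\le1$, set
$$\nu_r=\mu^{p,r}_{t-r^2},\qquad\Theta(r)=\Theta(p,t;r)=\frac1{2\pi}\int\rho\,d\nu_r,\qquad\mathcal I(r)=\int\rho\,(|\phi|^2+|D|),$$
where $\mathcal I(r)$ is computed at time $-1$ in the blow-up at $(p,t,r)$. We tacitly cut off the measures near the boundary of the flat region, which causes errors $O(r)$. In this blow-up $D\ge-Cr\sqrt e$. So \eqref{huisken} gives
\begin{equation}\label{mono}
r\,\Theta'(r)\ge c\,\mathcal I(r)-Cr,\qquad\dd(\nu_r,\nu_{r'})\le C\int_r^{r'}\big(\mathcal I^{1/2}+\mathcal I+s\big)\frac{ds}s.
\end{equation}
The Gaussian densities of $X$ are at most $2$. Hence \eqref{standing} and \eqref{mono} imply
\begin{equation}\label{entropy}
\Theta(p,t;r)\le2+o(1)\quad\text{as }k\to\infty,
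\end{equation}
uniformly for bounded $(p,t)$ and $r\le1$.

Monotonicity alone would allow the directions of the rays to drift over the unboundedly many scales between $\eps_k$ and $1$. The next proposition excludes this.

\begin{proposition}\label{cone}
There is $\delta_0>0$ with the following property. For every $\eta>0$ there are $A$ and $k_0$ such that, if $k\ge k_0$, $|p|\le2$, $|t|\le4$, $s\ge\eps_k/\delta_0$ and $\Theta(p,t;s)\ge2-\delta_0$, then
$$\dd(\nu_r,[X])\le\eta\quad\text{for }As\le r\le1.$$
\end{proposition}

\subsection{A \L ojasiewicz inequality}

\begin{lemma}\label{loj}
There are $\delta_2,\beta,C>0$ with the following property. Let $\eps_k\le r\le\frac12$, and suppose that $\dd(\nu_{r'},[X])\le\delta_2$ for all $r'\in[r,1]$. Put
$$\vartheta=\int_r^{2r}\mathcal I(s)\frac{ds}s+r^\beta+(\eps_k/r)^\beta.$$
Then $|\Theta(\bar r)-2|\le C\vartheta$ for some $\bar r\in[r,2r]$.
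\end{lemma}

\begin{proof}
Since $\Theta$ is bounded, we may assume that $\vartheta$ is small. Let $R_0\ge2$ be the absolute constant fixed in Step 3. Choose $\bar r\in[r,2r]$ such that $\mathcal I(\bar r)\le C\vartheta$ and such that, in the blow-up at $(p,t,\bar r)$, the time $-1$ is $K$-good in $B_{2R_0}$ with $K\le C$. We work in this blow-up at time $-1$. Both $\bar r$ and the parameter $\eps$ are at most $C\vartheta^{1/\beta}$.

Set $\kappa=\vartheta^{1/3}$ and $L=\vartheta^{-N}$, where $N\ge2$ is so large that the factor $L^{-c}$ in Lemma \ref{rate} is at most $\vartheta^2$. Take $\beta$ so small that $\eps+\bar r\le L^{-20}$. We truncate all integrals at radius $c/\bar r$, which causes negligible errors.

Let $\mathcal C_1,\dots,\mathcal C_4$ be disjoint circular cones about the rays of $X$, with axes $w_i\in\{\pm a_1,\pm a_2\}$. With $\hat x=x/|x|$, put
$$P_i(R)=\int_{\mathcal C_i\cap\partial B_R}T\hat x,\qquad M_i(R)=\int_{\mathcal C_i\cap\partial B_R}x\times T\hat x.$$
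Call $R\in[\kappa,R_0]$ \emph{conical} if $\dd(\mu^{0,R}_{-1},[X])\le\delta_3$. We fix a small $\delta'$, and then a smaller $\delta_3$, so that two things hold at each conical radius. First, Lemmas \ref{thin} and \ref{rate} apply at $q=Rw_i$ with $\ell=\delta'R$. Second, $\varrho\ge cR$ on $\partial B_R$ outside the four balls $B_\ell(Rw_i)$; this follows from \eqref{energy}, \eqref{clear} and the goodness of the time. For $|x|\ge R_0$, the hypothesis and \eqref{clear} give $\varrho\ge c|x|$ on the boundaries of the cones, if $\delta_2$ is small.

Suppose that all radii in $[R,R_0]$ are conical. By \eqref{decay}, $e\le\vartheta^{10}$ on the lateral boundary of $\mathcal C_i\setminus B_R$. Apply \eqref{weighted} to a rotation field restricted to $\mathcal C_i\setminus B_R$, and \eqref{divT} to a constant field. This gives
\begin{equation}\label{PM}
|M_i(R)|\le C\vartheta^{1/2},\qquad|P_i(R)-P_i(R')|\le C\sqrt{R'}\quad\text{for }R\le R'\le R_0.
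\end{equation}

\emph{Step 1: if $\delta_2$ and $\vartheta$ are small, then all $R\in[\kappa,R_0]$ are conical.}
Otherwise take counterexamples with $\delta_2,\vartheta\to0$, and let $R_*\ge\kappa$ be the largest radius at which $\dd(\mu_{-1}^{0,R_*},[X])=\delta_3$. Since $\mu_{-1}\to[X]$, we have $R_*\to0$. Since $KR_*\to0$, Proposition \ref{compact} applies to the blow-ups at $(0,-1,R_*)$ and yields a varifold $V$.

Outside $B_1$, $V$ is close to $X$ at every scale. So it consists there of four straight half-lines of multiplicity one. For each fixed $R'$ we have $P_i(R')\to2\pi w_i$, by Lemma \ref{thin}(ii) with arbitrarily small $\eta$ and $\ell$. By \eqref{PM}, the half-lines therefore have directions $w_i$. Their angular momenta vanish, since $\vartheta^{1/2}/R_*\to0$. Hence $V=X$ outside $B_1$, and Corollary \ref{parity} gives $V=X$ everywhere. This contradicts the choice of $R_*$.

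\emph{Step 2: estimates on spheres.} Set
$$E(R)=\int_{\partial B_R}e-8\pi,\qquad Q(R)=\int_{\partial B_R}|\iota_{\hat x}|^2.$$
We claim that
\begin{equation}\label{EQ}
|E(R)|+Q(R)\le C\vartheta/R^2\quad\text{for }\kappa\le R\le R_0.
\end{equation}
In each cone, Lemma \ref{thin}(iii) provides a point $z=z(y)$ within $C\eps$ of $\partial B_R$. Let $a'$ be given by Lemma \ref{rate}. The energy on $\mathcal C_i\cap\partial B_R$ outside $B_{L\eps}(z)$ is negligible. Inside this ball, $\hat x=\hat z+O(\vartheta^2)$. So Lemma \ref{rate} and \eqref{flux} give
$$|a'\cdot\hat z|\int_{\mathcal C_i\cap\partial B_R}e=2\pi+O(\vartheta^2),\qquad M_i(R)=\pm2\pi\,z\times a'+O(\vartheta^2).$$
By \eqref{PM}, $|\hat z\times a'|^2\le C\vartheta/R^2$. Since $2|\iota_{\hat x}|^2=e-T(\hat x,\hat x)$, the claim follows.

The degree in each cone is $\pm1$ and does not depend on $R$. So \eqref{bog} and \eqref{flux} give
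\begin{equation}\label{tail}
E(R)\ge Q(R)-\vartheta^2\quad\text{for }R\ge R_0.
\end{equation}

\emph{Step 3: two radial multipliers.} Let $f$ be bounded with $\int_0^\infty f\rho\,dR=0$, and put $g=\rho^{-1}\int_0^Rf\rho$, so that $g'-Rg/2=f$. With $Y=g(|x|)\hat x$, identity \eqref{weighted} becomes
\begin{equation}\label{radial}
\int_0^\infty\rho fE\,dR=\int\rho\Big(2\Big(g'-\frac gR\Big)|\iota_{\hat x}|^2-\frac{2g}RD+2g\ang{\phi,\iota_{\hat x}}\Big).
\end{equation}
If $f=1$ on $(2,\infty)$, then $|g|\le2/R$ and $|g'-g/R|\le C/R^2$ there, with an absolute constant. We fix $R_0$ so that $2|g'-g/R|+|g|\le\frac12$ for $R\ge R_0$.

First take $f=\mathbf 1_{(2,\infty)}-c_1\mathbf 1_{(1,2)}$, for which $g=0$ on $(0,1)$. By \eqref{EQ}, \eqref{tail} and $\mathcal I(\bar r)\le C\vartheta$, identity \eqref{radial} gives
$$\int_{R_0}^\infty\rho Q\,dR\le C\vartheta+\frac12\int_{R_0}^\infty\rho Q\,dR.$$
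So this integral is at most $C\vartheta$.

Next take $f=1-c_2\mathbf 1_{(1,2)}$, for which $g=O(R)$ and $g'-g/R=O(R^2)$ near $0$. We obtain
$$2\pi|\Theta(\bar r)-2|=\Big|\int_0^\infty\rho E\,dR\Big|\le C\vartheta+C\int_0^\infty\rho\min\{R^2,1\}\,Q\,dR.$$
The radii $R<\kappa$ contribute at most $C\kappa^2\mu_{-1}(B_\kappa)\le C\vartheta$. The other radii contribute at most $C\vartheta$, by \eqref{EQ} and the previous bound.
\end{proof}

\subsection{Proof of Proposition \ref{cone}}
It suffices to show that $\nu_{r_k}\to[X]$ for any centers $(p_k,t_k)$ and scales $s_k$ satisfying the hypotheses, and any $r_k\le1$ with $r_k/s_k\to\infty$. Then $s_k\to0$. By \eqref{mono} and \eqref{standing}, any limit point of $p_k$ has density at least $2-\delta_0$ in $X$, so $p_k\to0$. Hence, for any fixed $r_1>0$, $\nu_r\to[X]$ uniformly for $r\in[r_1,1]$.

Put $F(r)=\Theta(r)-2+C_1r^\beta-(\eps_k/r)^\beta$ with $C_1$ large. By \eqref{mono}, $F$ is increasing and $\vartheta\le C(F(2r)-F(r))$. Let $r_*\in[s_k,r_1]$ be the smallest radius such that $\dd(\nu_r,[X])\le\delta_2$ on $[r_*,1]$. For $r_*\le r\le\frac12$ and $r'\in[r,2r]$, Lemma \ref{loj} and \eqref{mono} give
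$$\max\{|F(r)|,|F(2r)|\}+\dd(\nu_r,\nu_{r'})^2\le C\,(F(2r)-F(r)).$$
So the positive part of $F$ decays geometrically as $r$ decreases, and the negative part decays geometrically as $r$ increases. Moreover, $F(r_*)\ge-2\delta_0^\beta-o(1)$, and $F\le Cr_1^\beta+o(1)$ on $[r_*,2r_1]$. Summing over dyadic scales, we get
$$\dd(\nu_r,[X])\le Cr_1^{\beta/2}+C\delta_0^{\beta/2}(r_*/r)^c+o(1)\quad\text{for }r_*\le r\le r_1.$$
If $\delta_0$ and $r_1$ are small, the right-hand side is eventually less than $\delta_2/2$. By continuity, $r_*=s_k$. We conclude by taking $r=r_k$ and letting $k\to\infty$ and then $r_1\to0$. \qed

\section{Separated lines and their past}\label{s:split}

Let $\ell_1^\pm=\R a_1\pm\frac12e_3$ and $\ell_2^\pm=\R a_2\mp\frac12e_3$, and let $S^\pm=\ell_1^\pm\cup\ell_2^\pm$. The sign records which line lies on top. For a given sign, we consider the tubes
$$N_i(\eta)=\{x:\dist(x,\ell_i^\pm)<\eta(1+|x|)\},$$
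which are disjoint for small $\eta$.

\begin{definition}
A triple $(p,t,s)$, with $|p|\le2$, $|t|\le3$ and $0<s\le2$, is \emph{$\delta$-split with sign $\pm$} if $\dd(\mu^{p,s}_{t'},[S^\pm])\le\delta$ for all $t'\in[t-s^2,t]$.
\end{definition}

We take $\delta$ so small that no translate of $[X]$ is within $2\delta$ of $[S^\pm]$. By \eqref{standing}, split triples for $U_k$ then have $s\to0$ uniformly as $k\to\infty$. Fix $A_0$ such that $S^\pm$ has Gaussian density at least $2-\delta_0/2$ at scale $A_0$ about the origin. For $\delta$ small, every $\delta$-split triple satisfies
\begin{equation}\label{high}
\Theta(p,t+A_0^2s^2;A_0s)\ge2-\delta_0.
\end{equation}
As in the previous proof, it follows that also $p\to0$ uniformly.

\begin{lemma}\label{locate}
Let $\delta$ be small, and blow up $U_k$ at a $\delta$-split triple with $s\ge\eps_k/\delta$. For every $\eta>0$ there are $A,c>0$ such that the following hold for $k$ large, $t'\in[-\frac12,0]$ and $|x|\le1/(4s)$.
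\begin{enumerate}[(i)]
\item We have $\dd(\mu^{0,R}_{A_0^2-R^2},[X])\le\eta$ for $A\le R\le1/s$. Moreover, $\varrho(x,t')\ge c|x|$ if $|x|\ge A$ and $\dist(x,X)\ge\eta|x|$.
\item If $\delta$ is small depending on $\eta$, then $\varrho(x,t')\ge c(1+|x|)$ for $x\notin N_1(\eta)\cup N_2(\eta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first claim in (i) is Proposition \ref{cone}, which applies by \eqref{high}. The second claim follows from the first, with a smaller $\eta$, and from \eqref{clear} at a radius comparable to $\eta|x|$. For (ii), use (i) for large $|x|$. In the remaining bounded region, use \eqref{clear} and the closeness to $[S^\pm]$.
\end{proof}

The next proposition is the key step. It bounds the dissipation in the whole past of a split configuration.

\begin{proposition}\label{past}
Let $\delta$ be small, and let $(p_k,t_k,s_k)$ be $\delta$-split for $U_k$, with $s_k\ge\eps_k/\delta$ and $s_k/\eps_k\to\sigma\in(0,\infty]$. In the blow-ups at these triples, $u$ eventually has degree $\pm1$ around each tube for $t\in[-\frac12,0]$. Moreover, for every $R_1$,
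$$\limsup_{k\to\infty}\int_{-R_1}^{-1/2}\int_{B_{R_1}}|v|^2\le C\sigma^{-1-1/20},$$
with $C$ independent of $R_1$ and $\sigma$.
\end{proposition}

\begin{proof}
The blow-ups have parameter $\eps\to1/\sigma$. Choose $t'\in[-\frac12,-\frac14]$ which is $K$-good in $B_2$, with $K\le C$, and write $\mu=\mu_{t'}$. For a fixed small $\ell$, and $\delta$ small enough, Lemmas \ref{thin} and \ref{rate} apply to each line, at its point $q=\pm\frac12e_3$, with $L=\eps^{-1/20}$. They give points $z_i=z(0)$ with $z_i\cdot a_i=0$, and show that the degrees are $\pm1$.

We first bound the energy of each line from below. We use $e\ge J\cdot a'$, and apply \eqref{flux} to the disks in which the planes orthogonal to $a'$ cut $B_{L\eps}(z_i)$. By Lemma \ref{rate},
$$\mu(B_{L\eps}(z_i))\ge\eps\int_{-L}^L\Big(2\pi-C\exp\big(-c\sqrt{L^2-y^2}\big)-CL^{-8}\Big)dy\ge4\pi L\eps-\frac{C\eps}L.$$

Fix disjoint tubes $N_i=N_i(\eta)$. For $R\ge L\eps$, the plane $\{x\cdot a_i=0\}$ cuts $N_i\cap\partial B_R(z_i)$ into two pieces. On their boundaries we have $\varrho\ge cR-C\eps$. For $R\le\ell$ this follows from Lemma \ref{thin}(i), and for $R\ge\ell$ from Lemma \ref{locate}(ii), applied with tubes much thinner than $\ell$. So the degree on each piece is independent of $R$ and equals $\pm1$. By \eqref{flux}, \eqref{decay} and $e\ge|J|$,
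$$\mu(N_i\cap B_R(z_i))\ge4\pi R-C\eps/L-o_k(1)\quad\text{for each fixed }R\ge1.$$

We now move the centers to the origin. By Lemma \ref{locate}(i), for large $R$ the energy in $N_i$ near $\partial B_R$ is concentrated within a small angle of $\pm a_i$. Since $z_i\cdot a_i=0$, the difference $|x|-|x-z_i|$ is small in that region. Hence
$$\liminf_{k\to\infty}\mu(B_R)\ge8\pi R-C\sigma^{-1-1/20}-w(R)\quad\text{for all }R>0,$$
where $w$ is bounded and $w(R)\to0$ as $R\to\infty$. Integrate this inequality against $-\partial_R\rho_{\lambda^2}$, whose total integral is $(4\pi)^{-1/2}\lambda^{-1}$. We get
\begin{equation}\label{lower}
\liminf_{k\to\infty}\frac1{2\pi}\int\rho_{\lambda^2}\,d\mu\ge2-\frac{C\sigma^{-1-1/20}+o_\lambda(1)}\lambda,
\end{equation}
where $o_\lambda(1)\to0$ as $\lambda\to\infty$.

Apply \eqref{huisken} with $\zeta=1$ and center $(0,t'+\lambda^2)$, between the times $-R_1$ and $t'$. At time $-R_1$ the Gaussian density is at most $2+o_k(1)$, by \eqref{entropy}. At time $t'$ it is bounded below by \eqref{lower}. The negative part of $D$ contributes $o_k(1)$, because $s_k\to0$. Hence
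$$\limsup_{k\to\infty}\int_{-R_1}^{t'}\int\rho_\tau|v-\iota_{x/2\tau}|^2\le\frac{C\sigma^{-1-1/20}+o_\lambda(1)}\lambda.$$
For large $\lambda$, on $B_{R_1}\times[-R_1,t']$ we have $\rho_\tau\ge c/\lambda$ and $|\iota_{x/2\tau}|^2\le R_1^2\lambda^{-4}e$. Multiply by $\lambda$ and let $\lambda\to\infty$.
\end{proof}

\begin{corollary}\label{step}
Fix $\delta$ small. There are $\Lambda_*$ and $k_0$ with the following property. Let $k\ge k_0$, and let $(p,t,s)$ be $\delta$-split for $U_k$ with $|t|\le2$ and $s\ge\Lambda_*\eps_k$. Then there is a $\delta$-split triple $(p',t-s^2,s')$ with the same sign, such that $|p'-p|\le s$ and $s/2\le s'\le2s$.
\end{corollary}

\begin{proof}
Otherwise there are counterexamples with $k\to\infty$ and $s/\eps_k\to\infty$. By Propositions \ref{past} and \ref{compact}, their blow-ups subconverge on $\R^3\times(-\infty,-\frac12)$ to a static varifold $V$. We have $\dd(2\pi|V|,[S^\pm])\le\delta$, and the blow-down of $V$ is $X$ by Lemma \ref{locate}(i). Since $V$ is not a translate of $X$, Corollary \ref{parity} shows that it consists of two disjoint lines with directions $a_1,a_2$. So $V=p''+s''S^\pm$ with the same sign, where $p''$ is close to $0$ and $s''$ is close to $1$. Thus $(p+sp'',t-s^2,ss'')$ is eventually $\delta$-split, a contradiction.
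\end{proof}

\section{Attraction of skew vortex lines}\label{s:attr}

We now show that two distant vortex lines which are not parallel must deflect each other.

\begin{proposition}\label{attract}
There is $\eta>0$ such that, for any constants $C,c>0$, there is $\sigma_*$ with the following property. For $\sigma\ge\sigma_*$, put $N_i=\sigma N_i(\eta)$ and $d=\dist(\cdot,N_1\cup N_2)$. Then there is no critical point of $E_1$ on $\R^3$, with $|u|\le1$ and $\mu(B_R(x))\le CR$, such that:
\begin{enumerate}[(i)]
\item $|b|\le h$, $e\le Ch^2$ and $e\le C\exp(-cd)$;
\item $\dd(\mu^{0,\sigma},[S^\pm])\le\eta$, and $u$ has degree $\pm1$ around each tube;
\item $\mu^{0,R}\to[X]$ as $R\to\infty$.
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose that there is one, and label the tubes so that $N_1$ is on top. For $\eta$ small,
\begin{equation}\label{gap}
|x'-y'|\ge\max\{0.99\,\sigma,\ c(|x'|+|y'|)\}\quad\text{for }x'\in N_1,\ y'\in N_2.
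\end{equation}
Let $\chi=\chi_0(\dist(\cdot,N_2)-\dist(\cdot,N_1))$, where $\chi_0$ is smooth and increases from $0$ to $1$ on $[-1,1]$. We compute the vertical force
$$\mathcal F=\int T(\nabla\chi,e_3)$$
in two ways. On $\spt\nabla\chi$ both tubes lie within distance $d+1$. So \eqref{gap} gives $d\ge0.495\,\sigma-1$ and $d\ge c|x|-C$ there, and the integral converges.

\emph{Step 1: $\mathcal F=0$.} Let $\zeta_R$ be a cutoff at scale $R$. Since $\dv T=0$, we have $\mathcal F=-\lim_{R\to\infty}\int\chi\,T(\nabla\zeta_R,e_3)$. Any blow-down $\bar T$ of $T$ is divergence-free and, by (iii), is supported in $\{x_3=0\}$. So $\bar Te_3=0$, as in the discussion after Proposition \ref{compact}. On the support of $\nabla\zeta_R$, the function $\chi$ is constant in a conical neighborhood of each ray of $X$. Hence the limit is zero.

\emph{Step 2: the linearized stress.} Put $m=|\nabla u|^2+2h^2$, so that $|J|\le e\le m\le Ch^2$. By \eqref{bochner},
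$$(1-\Delta)h=m,\qquad(1-\Delta)b=J.$$
Thus $h=G*m$ and $b=G*J$, where $G=\exp(-|x|)/4\pi|x|$. Where $d$ exceeds a large constant, $\Delta h\ge(0.995)^2h$. Comparison with radial solutions on balls gives
\begin{equation}\label{sharp}
h\le C\exp(-0.99\,d),\qquad m\le C\exp(-1.98\,d).
\end{equation}

For a function $f$, set $S(f)=(|\nabla f|^2+f^2)I-2\nabla f\otimes\nabla f$. Then $\dv S(f)=2(f-\Delta f)\nabla f$. Where $|u|\ge\frac12$ we have
$$\ang{\nabla_ku,\nabla_lu}=|u|^{-2}(\partial_kh\,\partial_lh+j_kj_l),$$
and $j=\curl b$ by the Euler--Lagrange equations. Therefore, on $\spt\nabla\chi$,
$$T=S(h)+T'+O(h^3),\qquad T':=(|j|^2-|b|^2)I-2j\otimes j+2b\otimes b.$$

Let $b$ be any divergence-free field for the moment, and put $j=\curl b$ and $J=b-\Delta b$. Then $\dv T'=2j\times J$, and the tensor
$$W_{lk}=T'_{lk}+\sum_nS(b_n)_{lk}-2J_lb_k$$
satisfies $\sum_l\partial_lW_{lk}=0$. We apply this to $\hat b=-\curl(\zeta j/|u|^2)$, where $\zeta$ is a cutoff equal to $1$ near $\spt\nabla\chi$ and supported within distance $1$ of it. This field decays exponentially. It equals $b$ near $\spt\nabla\chi$, because $\omega=-d(j/|u|^2)$ where $u\ne0$. Hence $\int W(\nabla\chi,e_3)=0$. Since $|J||b|\le Ch^3$, \eqref{sharp} gives
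\begin{equation}\label{lin}
\mathcal F=\int\Big(S(h)-\sum_nS(b_n)\Big)(\nabla\chi,e_3)+O(\exp(-1.4\,\sigma)).
\end{equation}

\emph{Step 3: the interaction integral.} Let $f=G*g$, where $|g|\le m$. Write $g_1=\chi g$, $g_2=(1-\chi)g$ and $f_i=G*g_i$. By \eqref{gap} and \eqref{sharp}, three tensors decay exponentially at infinity: $S(f_1)$ on $\spt(1-\chi)$, $S(f_2)$ on $\spt\chi$, and the cross term $S(f)-S(f_1)-S(f_2)$ everywhere. We integrate by parts, against $1-\chi$ for the first and against $\chi$ for the other two. This gives
$$\int S(f)\nabla\chi=2\int(1-\chi)g_1\nabla f_1-2\int\chi g_2\nabla f_2-2\int\chi(g_1\nabla f_2+g_2\nabla f_1)=-2\int g_1\nabla f_2.$$
So the main term in \eqref{lin} equals
\begin{equation}\label{interaction}
2\iint\chi(x)(1-\chi(y))\big(m(x)m(y)-J(x)\cdot J(y)\big)\big(-\partial_3G(x-y)\big)\,dx\,dy.
\end{equation}
Since $|J|\le m$, the integrand is nonnegative where $x_3\ge y_3$.

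Consider instead a pair with $x_3<y_3$ at which the integrand is nonzero. Let $x'\in\overline N_1$ and $y'\in\overline N_2$ be nearest points to $x$ and $y$, and put $r_1=|x-x'|+|y-y'|$ and $r_2=|x-y|$. Then $r_1\le d(x)+d(y)+2$. By \eqref{gap}, $|x|+|y|+|x'|+|y'|\le C(r_1+r_2)$. Moreover,
$$r_1\ge x'_3-y'_3\ge(1-2\eta)\sigma-C\eta(r_1+r_2),$$
where $C$ depends only on $X$. For $\eta$ small, it follows that $1.98\,r_1+r_2\ge1.9\,\sigma+c(|x|+|y|)$. By \eqref{sharp}, these pairs contribute $O(\exp(-1.9\,\sigma))$ to \eqref{interaction}.

For a lower bound, let $Q_i$ be the cylinder of radius and half-length $\sigma/100$ about the $i$-th line, centered on the $x_3$-axis, and let $V_i=\int_{Q_i}J$. By \eqref{flux} and (ii), both $|V_i\cdot a_i|$ and $\mu(Q_i)$ are close to $2\pi\sigma/50$, with a relative error that is small when $\eta$ is small and $\sigma$ is large. Since $|V_i|\le\mu(Q_i)$, the vector $V_i$ is nearly parallel to $\pm a_i$. As $a_1$ and $a_2$ are not parallel,
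$$\int_{Q_1}\int_{Q_2}\big(m(x)m(y)-J(x)\cdot J(y)\big)\ge|V_1||V_2|-V_1\cdot V_2\ge c\sigma^2.$$
On $Q_1\times Q_2$ we have $\chi(x)(1-\chi(y))=1$ and $-\partial_3G(x-y)\ge c\sigma^{-1}\exp(-1.03\,\sigma)$. Altogether,
$$\mathcal F\ge c\sigma\exp(-1.03\,\sigma)-C\exp(-1.4\,\sigma).$$
For large $\sigma$ this contradicts Step 1.
\end{proof}

\section{Proofs of the main results}\label{s:proof}

\subsection{Proof of Theorem \ref{main}}
Suppose that the limit is the sum of the two smooth flows near $(x_0,t_0)$. Choose coordinates so that $(x_0,t_0)=(0,0)$ and $a_1,a_2\in\{x_3=0\}$. For small $|t|$, the projections of $\gamma^1_t$ and $\gamma^2_t$ to this plane cross at a single point near $0$. Let $w(t)$ be the height of $\gamma^1_t$ minus the height of $\gamma^2_t$ over that point. Then $w(0)=0$ and $w'(0)=(\kappa_1-\kappa_2)\cdot e_3\neq0$. We choose the direction of $e_3$ so that $w>0$ for $t<0$ and $w<0$ for $t>0$.

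Take $\eta$ from Proposition \ref{attract}. Then fix $\delta\le\eta$ so small that the results of Section \ref{s:split} hold, including Lemma \ref{locate}(ii) for this $\eta$.

\emph{Step 1: choice of the flows.} Blow up the limit flow at $(0,0,r_k)$, where $r_k\to0$. These blow-ups converge to $[X]$, and for large $k$ they have two properties.
\begin{enumerate}[(a)]
\item There is a $\frac\delta2$-split triple $(p_k,1,s_k)$ with sign $-$, where $s_k=|w(r_k^2)|/r_k$.
\item No triple with $t\in[-2,-1]$ is $2\delta$-split with sign $-$.
\end{enumerate}
Indeed, the curvatures tend to zero at all the scales involved, and the tangents tend to $a_1,a_2$. So (a) is immediate, and a triple as in (b) would force $w(r_k^2t)<0$.

Let $U_k$ be the blow-up at $(0,0,r_k)$ of one of the given solutions, with a parameter chosen very small depending on $k$. The energy measures converge locally uniformly in time, because they are semi-decreasing \cite[Section 3.3]{PPS} and the limit is continuous in time. So we can arrange that \eqref{standing} holds, that $s_k/\eps_k\to\infty$, and that $(p_k,1,s_k)$ is $\delta$-split for $U_k$.

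We can also arrange that $U_k$ has no $\delta$-split triple with sign $-$ and $t\in[-2,-1]$. Otherwise such triples would exist, for fixed $k$, along a sequence $\eps\to0$. If their scales stay bounded below, this contradicts (b). If their scales tend to zero, then \eqref{high} and \eqref{mono} give a point of Gaussian density at least $2-\delta_0$ in the limit flow, at a time when it is smooth and embedded. This is also impossible.

\emph{Step 2: going backward.} Increase $\Lambda_*$ so that $\Lambda_*/2\ge\max\{1/\delta,\sigma_*\}$. Here $\sigma_*$ corresponds to the constants in \eqref{growth}--\eqref{decay} and Lemma \ref{locate}(ii). Starting from $(p_k,1,s_k)$, apply Corollary \ref{step} repeatedly, as long as the scale is at least $\Lambda_*\eps_k$.

All the resulting triples have sign $-$. Each step goes back in time by at least $(\Lambda_*\eps_k)^2$ and at most $o(1)$. By Step 1 the chain cannot enter the time interval $[-2,-1]$. So it ends at a triple whose scale lies in $[\Lambda_*\eps_k/2,\Lambda_*\eps_k)$. The number of steps tends to infinity with $k$, since $s_k/\eps_k\to\infty$.

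\emph{Step 3: an eternal solution.} Blow up $U_k$ at scale $\eps_k$ about the last triple, and number the triples from the end. Along a subsequence we obtain a solution $U$ of \eqref{gf} with $\eps=1$ on $\R^3\times\R$. The triples converge to $(q_m,\tau_m,\sigma_m)$, for $m\ge0$, with
$$\sigma_m\ge\Lambda_*/2,\qquad\tau_m-\sigma_m^2=\tau_{m-1}.$$
In particular $\tau_m\to\infty$. Scaling back the estimate of Proposition \ref{past} gives
\begin{equation}\label{finite}
\int_{-\infty}^{\tau_{m-1}}\int_{\R^3}|v|^2\le C\sigma_m^{-1/20}\quad\text{for all }m\ge1.
\end{equation}

If $(\sigma_m)$ is unbounded, then \eqref{finite} shows that $U$ is stationary. In this case we center $U$ at $q_0$ and put $\sigma=\sigma_0$. If $(\sigma_m)$ is bounded, then \eqref{finite} shows that the total dissipation of $U$ is finite. So the translates of $U$ centered at $(q_m,\tau_m)$ subconverge to a stationary solution, and we let $\sigma$ be the corresponding limit of $\sigma_m$.

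In both cases we have a critical point of $E_1$ on $\R^3$ and a number $\sigma\ge\sigma_*$. We check the hypotheses of Proposition \ref{attract}; all the estimates involved are uniform in $k$ and $m$. The growth bound and (i) follow from \eqref{growth}--\eqref{decay}, whose error terms vanish in the limit, and from Lemma \ref{locate}(ii). Hypothesis (ii) follows from the definition of a split triple and from Proposition \ref{past}. Hypothesis (iii) follows from Lemma \ref{locate}(i). This contradicts Proposition \ref{attract}. \qed

\subsection{Proof of Corollary \ref{reconnect}}
Let $B$ be a small ball about $x_0$. For $t$ near $t_0$, the flow meets $\partial B$ transversally in four points. For $t>t_0$ it consists in $B$ of two arcs and possibly some closed curves. A closed curve would have to shrink to $x_0$ as $t\downarrow t_0$, since the flow is smooth elsewhere. This is impossible, because the convex hull of a closed curve moving by curvature decreases in time.

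Suppose that the arcs join the four ends as they did before the collision. As $t\downarrow t_0$, the arc joining the ends of $\gamma^i$ converges smoothly to $\gamma^i_{t_0}$ away from $x_0$. No mass concentrates at $x_0$, by \eqref{growth}. So this arc continues $\gamma^i$ as a Brakke flow of multiplicity one, which does not vanish and has Gaussian density one at $(x_0,t_0)$. By Brakke's regularity theorem \cite{Brakke,KT,Tonegawa}, it is smooth across $(x_0,t_0)$. The limit is then a sum of two smooth flows with a transversal collision, contrary to Theorem \ref{main}.

So the ends are joined differently. By Lemma \ref{rate}, each smooth arc of multiplicity one carries degree $\pm1$, which orients it. The degrees around the four ends do not change in time. Hence each new arc joins an incoming end to an outgoing end, and only the stated pairing remains. \qed

\end{document}
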